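\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the Wiener criterion for double-phase and generalized Orlicz parabolic equations in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a necessary and sufficient Wiener-type condition for boundary regularity in arbitrary space-time domains for parabolic equations with generalized Orlicz growth. It applies to double-phase equations with $\frac{2n}{n+1}<p<q\le p+\alpha$ and $p,q\ne2$, the case $p<2<q$ included, and needs no continuity in time. For growth functions independent of $(x,t)$ we determine exactly when the regular points do not depend on the coefficients.
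\end{abstract}

\section{Introduction}

The subject of this paper is boundary regularity for parabolic equations with non-standard growth. In an arbitrary bounded open set $\Theta\subset\R^{n+1}$, $n\ge2$, we consider the equation
\begin{equation}\label{eq}
u_t-\dv\A(x,t,\nabla u)=0 .
\end{equation}
Here $\A:\R^{n+1}\times\R^n\to\R^n$ is a Carath\'eodory field such that, with positive constants $K_1,K_2$,
\begin{equation}\label{str}
\begin{gathered}
\A(x,t,\xi)\,\xi\ge K_1\varphi(x,t,|\xi|),\qquad |\A(x,t,\xi)|\le K_2\frac{\varphi(x,t,|\xi|)}{|\xi|},\\
\big(\A(x,t,\xi)-\A(x,t,\xi')\big)(\xi-\xi')>0\quad\text{for }\xi\ne\xi'.
\end{gathered}
\end{equation}
The growth function $\varphi$ is Borel measurable, and for some $\frac{2n}{n+1}<p\le q$ and $A\ge1$
\begin{equation}\label{pq}
\lambda^p\varphi(x,t,s)\le\varphi(x,t,\lambda s)\le\lambda^q\varphi(x,t,s)\quad(\lambda\ge1,\ s\ge0),\qquad A^{-1}\le\varphi(x,t,1)\le A .
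\end{equation}
In the space variable we impose the condition used for bounded solutions in the elliptic theory:
\begin{itemize}
\item[($A$)] $\varphi(x,t,s)\le A\,\varphi(y,t,s)$ whenever $1\le s\le|x-y|^{-1}$.
\end{itemize}
The main example is the double-phase function
\begin{equation}\label{dp}
\varphi(x,t,s)=s^p+a(x,t)s^q,\qquad q\le p+\alpha,
\end{equation}
where $a\ge0$ is bounded, $\alpha$-H\"older continuous in $x$ uniformly in $t$, and only measurable in $t$. Orlicz functions $\varphi(s)$ and the functions $s^{p(x,t)}$, with an exponent that is log-H\"older continuous in $x$, are further examples.

For elliptic equations of $p$-Laplace type, regular boundary points are characterized by the Wiener test, and so they do not depend on the coefficients \cite{LSW,Maz,KM}. For the heat equation the criterion is due to Evans and Gariepy \cite{EG}. There the coefficients do matter: by Petrovskii's theorem \cite{Pet}, the equations $u_t=\Delta u$ and $u_t=2\Delta u$ have different regular points. The Perron method for the parabolic $p$-Laplacian was developed in \cite{KL}. For $p\ne2$ a constant factor does not affect regularity \cite{BBGP}, and Petrovskii-type tests were found in \cite{BBG}. Recently Avelin and Parviainen \cite{AP} proved a Wiener criterion for the $p$-parabolic equation, $p\ne2$, in arbitrary bounded open sets. This is the result closest to ours.

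Much less is known for non-standard growth. Savchenko, Skrypnik and Yevgenieva \cite{SSY} extended Kuusi's weak Harnack inequality \cite{Kuu} to double-phase equations with $2<p<q$, leaving the case $p<2<q$ aside. Interior H\"older continuity for $p\ge2$ was proved in \cite{KMS}. Using the weak Harnack inequality, Ciani, Henriques and Skrypnik \cite{CHS} found a sufficient condition for the regularity of a lateral point of a cylinder, when $2<p<q$ and $a$ is H\"older continuous also in time. Their condition involves the elliptic $p$- or $q$-capacity, and they raised the question of a capacity adapted to the equation. To our knowledge no necessary and sufficient condition was known, even in cylinders. We give one for arbitrary open sets.

We first fix the terminology. A function $u$ belongs to $\mathcal V(Q)$ if it is locally bounded in the open set $Q$ and $\varphi(x,t,|\nabla u|)\in L^1_{loc}(Q)$. It is a super-solution if the distribution
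\[
\mu:=u_t-\dv\A(x,t,\nabla u)
\]
is non-negative; $\mu$ is then called its Riesz measure. Sub-solutions and solutions are defined by $\mu\le0$ and $\mu=0$. We write $u_*(z)$ and $u^*(z)$ for the essential lower and upper limits of $u$ at $z$.

Let $f\in C(\partial\Theta)$. The upper class consists of the bounded super-solutions in $\Theta$ with $u_*\ge f$ on $\partial\Theta$, and $\overline Hf:=\inf u_*$ over this class. The lower class and $\underline Hf:=\sup u^*$ are defined symmetrically. A point $z_0=(x_0,t_0)\in\partial\Theta$ is \emph{regular} if
\[
\lim_{\Theta\ni z\to z_0}\overline Hf(z)=\lim_{\Theta\ni z\to z_0}\underline Hf(z)=f(z_0)\qquad\text{for all }f\in C(\partial\Theta).
\]
For $\varphi=s^p$ these are the usual Perron solutions, see \cite{KKP,Kuu2}.

In view of Petrovskii's theorem, quadratic growth has to be excluded. We assume at the point $z_0$:
\begin{itemize}
\item[($B$)] for $t$ near $t_0$ and $s\ge1$ we have $\varphi(x_0,t,s)=\varphi_1(t,s)+\varphi_2(t,s)$, where $\varphi_1,\varphi_2\ge0$ are Borel functions and, for some $\nu>0$ and all $\lambda\ge1$,
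\begin{equation}\label{B}
\varphi_1(t,\lambda s)\le A\lambda^{2-\nu}\varphi_1(t,s),\qquad \varphi_2(t,\lambda s)\ge A^{-1}\lambda^{2+\nu}\varphi_2(t,s).
\end{equation}
\end{itemize}
Either summand may vanish on any set of times. The function \eqref{dp} satisfies ($B$) at every point if $p,q\ne2$, and $s^{p(x,t)}$ does so if $|p(x_0,t)-2|\ge\nu$. Thus the equation may switch between singular and degenerate behaviour infinitely often as $t\uparrow t_0$.

We measure time by the \emph{clock} of the level $k$ at the radius $r$,
\[
\Gamma(k,r;t_1,t_2):=\frac1{k^2}\int_{t_1}^{t_2}\varphi\Big(x_0,t,\frac kr\Big)dt,\qquad \Gamma(k,r;t):=\Gamma(k,r;t,t_0),
\]
and, with $B_r=B_r(x_0)$, we set
\[
S(k,r):=\overline B_r\times\{t:\ 1\le\Gamma(k,r;t)\le2\}.
\]
Let $\varphi^*$ be the Young conjugate of $\varphi$ in $s$. For a ball $B$ and a compact set $E\subset B\times\R$ put
\[
\Cp(E,B):=\inf\iint\big\{\varphi(x,t,|\nabla v|)+\varphi^*(x,t,|G|)+G_0\big\}\,dx\,dt .
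\]
The infimum runs over all triples $(v,G,G_0)$ such that $0\le v\le1$, $v$ has compact support in $B\times\R$, $v=1$ near $E$, $G_0\ge0$, and $v_t\ge\dv G-G_0$ in distributions. The definition is modelled on the parabolic capacities of \cite{DPP,PPP,AKP}. Finally, with $\sup\emptyset=0$,
\[
\delta_\varepsilon(r):=\sup\big\{k\ge r:\ \varepsilon\Cp\big(S(k,r)\setminus\Theta,B_{2r}\big)\ge k|B_r|\big\}.
\]
We can now state the criterion.

\begin{theorem}\label{th1}
Let \eqref{str}, \eqref{pq} and ($A$) hold, and let ($B$) hold at $z_0\in\partial\Theta$. Then $z_0$ is regular if and only if
\begin{equation}\label{W}
\sum_{j=1}^\infty\delta_\varepsilon(2^{-j})=\infty\qquad\text{for every }\varepsilon>0 .
\end{equation}
In particular, the regularity of $z_0$ depends on $\varphi$ and $\Theta$, but not on the field $\A$.
\end{theorem}

The proof goes through a two-sided estimate of Kilpel\"ainen--Mal\'y type. For a measure $\mu$ set
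\[
D_\mu(r):=\sup\{k\ge r:\ \mu(S(k,r))\ge k|B_r|\},\qquad \mathbf P_R[\mu]:=\sum_{j=0}^\infty D_\mu(2^{-j}R).
\]
For the degenerate $p$-Laplacian, an upper bound by a related potential was proved in \cite{LSS}.

\begin{theorem}\label{th2}
Let \eqref{str}, \eqref{pq} and ($A$) hold, and let ($B$) hold at $z_0$. There is $C$, depending only on $n,p,q,K_1,K_2,A,\nu$, such that for all sufficiently small $R$ and every super-solution $0\le u\le1$ in $B_{CR}\times\R$ with Riesz measure $\mu$
\begin{equation}\label{pot}
C^{-1}\mathbf P_R[C^{-1}\mu]-CR\ \le\ u_*(z_0)\ \le\ C\Big(\mathbf P_R[C\mu]+R+\esssup_{t_0-R<t<t_0}\fint_{B_R}u\,dx\Big).
\end{equation}
\end{theorem}

Our last result shows that for Orlicz growth condition ($B$) cannot be weakened at all.

\begin{theorem}\label{th3}
Let $\varphi=\varphi(s)$ satisfy \eqref{pq}, and put $\A_0(\xi)=\varphi(|\xi|)|\xi|^{-2}\xi$. The following are equivalent.
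\begin{itemize}
\item[(a)] For some $A$ and $\nu>0$, the function $\varphi$ itself satisfies one of the two inequalities \eqref{B} for all $s,\lambda\ge1$.
\item[(b)] Condition ($B$) holds for some $A$ and $\nu>0$.
\item[(c)] In every bounded open set, all fields satisfying \eqref{str} have the same regular points.
\item[(d)] In every bounded open set, $\A_0$ and $2\A_0$ have the same regular points.
\end{itemize}
\end{theorem}

\begin{remark}
Petrovskii's phenomenon therefore persists for $s^2\log^\beta(e+s)$ with any $\beta\ge0$, and for every growth whose indices at infinity lie on both sides of $2$. We do not treat the sub-critical range $p\le\frac{2n}{n+1}$, nor criteria that depend on the field when ($B$) fails.
\end{remark}

Let us describe the proofs. Section~\ref{s2} contains the basic properties of super-solutions and the integral estimates. The main difficulty afterwards is that the clocks of different levels may run at different times. No single exponent describes the equation, even in a very small cylinder, so the separation into a $p$-phase and a $(p,q)$-phase used in \cite{SSY,KMS,CHS} is not available.

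In Section~\ref{s3} we prove the expansion of positivity. As in \cite[Chapter 4]{DGV}, we divide $u$ by a decreasing level, which here solves an ordinary differential equation. The Modica--Mortola use of Young's inequality \cite{MM} then gives a logistic inequality for the size of the positivity set. Under condition ($B$) this leads to a weak Harnack inequality at a prescribed time.

Theorem~\ref{th2} is proved in Section~\ref{s4}. For the upper bound we raise the levels step by step, as in \cite{KM}. The key point is Lemma~\ref{loc}, which keeps large masses away from the point. It uses a family of shrinking balls, one for each dyadic level, whose gaps are controlled by the degenerate part of the clock at high levels and by the singular part at low levels. For pure powers, statements of this kind go back to \cite{DH,ShSh}. Theorems~\ref{th1} and~\ref{th3} are proved in Sections~\ref{s5} and~\ref{s6}.

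\section{Auxiliary material and integral estimates}\label{s2}

By $\gamma$ we denote constants depending only on the data $n,p,q,K_1,K_2,A,\nu$. Decreasing $p$ and increasing $q$ in \eqref{pq}, we may assume that
\[
\frac{2n}{n+1}<p<2<q .
\]
We write $g(s)=\varphi(s)/s$, and often omit $(x,t)$. By \eqref{pq} and ($A$), for $r\le1$,
\begin{equation}\label{freeze}
\gamma^{-1}\varphi(x_0,t,s)\le\varphi(x,t,s)\le\gamma\varphi(x_0,t,s),\qquad x\in B_r,\quad 1\le s\le3/r .
\end{equation}
From \eqref{pq} we also have, for $a,b,\epsilon,\lambda>0$,
\begin{equation}\label{young}
g(a)b\le\epsilon\varphi(a)+\epsilon\varphi(b/\epsilon),\qquad\varphi^*(g(a))\le\varphi(a),\qquad\varphi^*(\lambda a)\le\max\{\lambda^{p'},\lambda^{q'}\}\varphi^*(a).
\end{equation}
Since $\varphi$ is equivalent to the convex function $\int_0^sg$, the space $L^\varphi$ is reflexive with dual $L^{\varphi^*}$, see \cite{HH}. On any fixed time interval and for $\lambda\ge1$,
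\begin{equation}\label{G}
\lambda^{p-2}\le\frac{\Gamma(\lambda k,r)}{\Gamma(k,r)}\le\lambda^{q-2},\qquad\lambda^p\le\frac{\Gamma(k,r/\lambda)}{\Gamma(k,r)}\le\lambda^q .
\end{equation}
Under ($B$) and for $k\ge r$ we have $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_i$ is built from $\varphi_i$, and
\begin{equation}\label{G12}
\Gamma_1(\lambda k,r)\le A\lambda^{-\nu}\Gamma_1(k,r),\qquad\Gamma_2(\lambda k,r)\ge A^{-1}\lambda^\nu\Gamma_2(k,r).
\end{equation}
If $r\le k\le2$, then $t_2-t_1\le2Ar^p\,\Gamma(k,r;t_1,t_2)$. We may therefore take all radii so small that all balls lie in $B_1$ and all time intervals lie where ($B$) holds. Condition ($B$) is not used before Theorem~\ref{wh}.

\subsection{Chain rule}

As in \cite{BGS}, mollification in space compensates for the lack of regularity in time.

\begin{lemma}\label{chain}
For $i=1,2$ let $u_i\in\mathcal V(Q)$ and $\partial_tu_i-\dv F_i=f_i+\mu_i$, where $f_i$ and $\varphi^*(|F_i|)$ are locally integrable and $\mu_i\ge0$ are measures. Let $\Phi\in C^2(\R^2)$ satisfy $\partial_i\Phi\ge c_i$, $c_i\in\R$, on a closed rectangle containing the range of $(u_1,u_2)$. Then, with $\Phi_i=\partial_i\Phi(u_1,u_2)$,
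\[
\partial_t\Phi(u_1,u_2)-\sum_i\dv(\Phi_iF_i)+\sum_iF_i\nabla\Phi_i\ge\sum_i(\Phi_if_i+c_i\mu_i).
\]
\end{lemma}

\begin{proof}
Mollify the equations in $x$, with radius $\epsilon$, and in $t$. Apply the classical chain rule and multiply by $0\le\zeta\in C_0^\infty(Q)$. The spatial mollification $(\dv F_i)^\epsilon$ is locally integrable, so the mollification in time can be removed. As $\epsilon\to0$, the only terms that need attention are
\[
\iint F_i\,\nabla\big(\zeta\,\partial_i\Phi(u_1^\epsilon,u_2^\epsilon)\big)^\epsilon dx\,dt .
\]
Along a subsequence the gradient tends a.e.\ to $\nabla(\zeta\Phi_i)$. It is bounded by a constant multiple of $1+s$, where
\[
s=\min\Big\{\frac1{2\epsilon},\ \fint_{B_{2\epsilon}(x)}w\,dy\Big\}
\]
and $w$ is $|\nabla u_1|+|\nabla u_2|$ restricted to a compact neighbourhood of the support of $\zeta$. Suppose that $s\ge1$. By \eqref{pq} and ($A$), at the points $y\in B_{2\epsilon}(x)$ where $w\ge s/2$ we have
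\[
\varphi(x,t,s)^{1/p}\,w/s\le\gamma\varphi(y,t,w)^{1/p}.
\]
These points contribute at least $s/2$ to the mean of $w$. Hence $\varphi(x,t,s)\le\gamma\big(1+\mathcal M[\varphi(w)^{1/p}]\big)^p$, where $\mathcal M$ is the maximal operator in $x$. This bound is locally integrable and does not depend on $\epsilon$. Young's inequality and dominated convergence finish the proof.
\end{proof}

Whenever a super-solution is evaluated at a time $t$, it is understood that $t$ is a Lebesgue point of $t\mapsto u(\cdot,t)\in L^1_{loc}$. Almost all times are of this kind, and $\mu$ does not charge them. Let $\Phi$ be concave, Lipschitz and piecewise $C^2$, with $\Phi'\ge c$ on an interval containing the range of $u$. Lemma~\ref{chain}, smoothing of $\Phi$ and Fatou's lemma give
\begin{equation}\label{ren}
\int\Phi(u)\zeta\,dx\Big|_{t_1}^{t_2}\ge\int_{t_1}^{t_2}\!\!\int\big\{\Phi\zeta_t+K_1|\Phi''|\varphi(|\nabla u|)\zeta-K_2|\Phi'|g(|\nabla u|)|\nabla\zeta|\big\}dx\,dt+c\int_{\{t_1\le t\le t_2\}}\zeta\,d\mu .
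\end{equation}
Here $\zeta\ge0$ has compact support in $x$, $\zeta$ and $\nabla\zeta$ are bounded, and $\zeta$ is continuous with $\zeta_t\in L^1$. In the same way, $\min\{u,k\}$ is a super-solution. If $u$ is a sub-solution, then $-u$ is a super-solution for the reflected field $-\A(x,t,-\xi)$, which also satisfies \eqref{str}.

\subsection{Comparison, compactness and existence}

\begin{lemma}\label{comp}
(i) Let $w$ be a sub-solution and $u$ a super-solution in $Q$. If, for $t_1\le t\le t_2$, the function $(w-u)_+$ vanishes outside a compact subset of $Q$, then $\int(w-u)_+^3dx$ is non-increasing on $(t_1,t_2)$.

(ii) The Riesz measures of a uniformly bounded sequence of super-solutions are locally bounded, and a subsequence converges a.e.\ to a super-solution.
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{chain} with $u_1=u$, $u_2=-w$ and $\Phi=-(-u_1-u_2)_+^3$, and use the monotonicity of $\A$.

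(ii) We follow \cite{BDGO,KKP}. Let $|u_i|\le M$. By \eqref{ren} with $\Phi=-(M-u)^2$ and the test function $\zeta^q$, and by \eqref{young}, $\varphi(|\nabla u_i|)$ is bounded in $L^1_{loc}$. So $\nabla u_i$ is bounded in $L^p_{loc}$, $\A(\nabla u_i)$ is bounded in $L^{q'}_{loc}$, and the measures are locally bounded. By \cite{Sim} a subsequence converges in $L^1_{loc}$ and a.e.

Take a smooth convex $\Psi$ with $\Psi(0)=0$, $0\le\Psi'\le3\delta$ and $\Psi''=1$ on $(-\delta,\delta)$. Lemma~\ref{chain} for $\Phi=3\delta u_i-\Psi(u_i-u_j)$ gives
\[
\iint_{\{|u_i-u_j|<\delta\}}\big(\A(\nabla u_i)-\A(\nabla u_j)\big)(\nabla u_i-\nabla u_j)\,\zeta\,dx\,dt\le\gamma(M,\zeta)\,\delta .
\]
For every $N$ and a.e.\ $(x,t)$, the product $(\A(\xi)-\A(\xi'))(\xi-\xi')$ has a positive minimum over $|\xi|,|\xi'|\le N$, $|\xi-\xi'|\ge1/N$. Letting $i,j\to\infty$, then $\delta\to0$ and then $N\to\infty$, we see that the gradients converge locally in measure. Hence the fluxes converge in $L^1_{loc}$ to the flux of the limit.
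\end{proof}

\begin{lemma}\label{exist}
Let $B$ be a ball, $0\le w_0\le\omega$ in $B$, and let $c(x,t)\ge0$ be bounded and vanish for $x\notin B$. There is a function $0\le w\le\omega$ on $\R^n\times(t_1,\infty)$ that vanishes for $x\notin B$, has $\varphi(|\nabla w|)$ integrable over bounded time intervals, tends to $w_0$ in $L^2(B)$ as $t\downarrow t_1$, and satisfies
\begin{equation}\label{pen}
w_t-\dv\A(x,t,\nabla w)\le c\,(\omega-w),\qquad\text{with equality in }B\times(t_1,\infty).
\end{equation}
\end{lemma}

\begin{proof}
For the field $\A+\epsilon|\xi|^{q-2}\xi$, the Cauchy--Dirichlet problem has a solution $w_\epsilon$ in $L^q(t_1,T;W_0^{1,q}(B))$ for every $T$, see \cite{Lio}. The test functions $(w_\epsilon)_-$ and $(w_\epsilon-\omega)_+$ give $0\le w_\epsilon\le\omega$. The test function $\zeta\min\{w_\epsilon/\delta,1\}$, $\delta\to0$, shows that the extension by zero satisfies the regularized version of \eqref{pen}. Moreover
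\[
\tfrac12\|w_\epsilon(t)\|_2^2+\int_{t_1}^t\!\!\int\big\{K_1\varphi(|\nabla w_\epsilon|)+\epsilon|\nabla w_\epsilon|^q\big\}\le\tfrac12\|w_0\|_2^2+\|c\|_\infty\omega^2|B|(t-t_1).
\]
So along a subsequence $w_\epsilon\to w$ a.e., $\nabla w_\epsilon\rightharpoonup\nabla w$ in $L^\varphi$, $\A(\nabla w_\epsilon)\rightharpoonup F$ in $L^{\varphi^*}$, and $\epsilon|\nabla w_\epsilon|^{q-1}\to0$ in $L^{q'}$. The limit satisfies \eqref{pen} with $F$ in place of $\A(\nabla w)$. It takes the value $w_0$ weakly, and hence strongly by the energy bound.

Test the equation for $w_\epsilon$ with $w_\epsilon\zeta$, where $0\le\zeta\in C_0^\infty(B\times(t_1,\infty))$, and apply Lemma~\ref{chain} to $\pm w^2$. Comparing the two identities gives
\[
\limsup_{\epsilon\to0}\iint\A(\nabla w_\epsilon)\nabla w_\epsilon\,\zeta\le\iint F\,\nabla w\,\zeta .
\]
By Minty's argument, $F=\A(\nabla w)$.
\end{proof}

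\subsection{Local $L^1$ estimates}

For $r\le k\le2$ we use the variables
\begin{equation}\label{var}
y=\frac{x-x_0}r,\qquad d\tau=\frac{\varphi(x_0,t,k/r)}{k^2}\,dt,\qquad w=\frac uk .
\end{equation}
The change of time is bi-Lipschitz. The new field $\tilde\A$ satisfies \eqref{str} with
\[
\tilde\varphi(y,\tau,s)=\frac{\varphi(x,t,ks/r)}{\varphi(x_0,t,k/r)},
\]
and both $\int u\,dx$ and $\mu$ are divided by $kr^n$.

\begin{lemma}\label{mass}
There are $m_1,\varkappa>0$, depending only on the data, with the following property. Let $0\le u\le1$ be a super-solution near $\overline B_r\times[t_1,t_2]$, and let $r\le k\le2$, $l\ge0$. Put
\[
v=(u-l)_+,\qquad\Gamma=\Gamma(k,r;t_1,t_2),\qquad\mathfrak m=\mu(\overline B_r\times[t_1,t_2]).
\]

(i) Let $0<\varrho(t)<\bar\varrho(t)\le r$ be non-increasing and absolutely continuous, and $\sigma=(\bar\varrho-\varrho)/r$. If $\int_{B_{\bar\varrho(t)}}v\,dx\le k|B_r|$ on $[t_1,t_2]$, then
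\[
\int_{B_{\varrho(t_2)}}v(x,t_2)\,dx\le2\int_{B_r}v(x,t_1)\,dx+2\mathfrak m+\gamma k|B_r|\int_{t_1}^{t_2}\sigma^{-m_1}\frac{\varphi(x_0,t,k/r)}{k^2}\,dt .
\]

(ii) If $\fint_{B_r}v\,dx\le k$ on $[t_1,t_2]$ and $\mathfrak m\le k|B_r|$, then for $M\ge1$
\[
\int_{B_{r/4}}\big(v(x,t_2)-Mk\big)_+dx\le\mathfrak m+\gamma(\Gamma+\Gamma^{-1})M^{-\varkappa/q}\,k|B_r| .
\]

(iii) If $\fint_{B_r}u\,dx\le k$ on $[t_1,t_2]$, then, with $Q=B_{r/4}\times(t_1,t_2)$,
\begin{gather}
\int_{B_{r/2}}u(x,t_1)\,dx\le2\int_{B_r}u(x,t_2)\,dx+\gamma\Gamma\,k|B_r|,\label{pers}\\
\mu(Q)+\iint_Q\Big\{\varphi(|\nabla u|)+\frac{g(|\nabla u|)+g(u/r)}r\Big\}dx\,dt\le\gamma(1+\Gamma)\,k|B_r|.\label{ener}
\end{gather}
\end{lemma}

\begin{proof}
We work in the variables \eqref{var}, with $0\le\tau\le\Gamma$. In (iii) take $l=0$, and in (ii) and (iii) take $\varrho=r/2$, $\bar\varrho=r$. Since $p>\frac{2n}{n+1}$, we can fix $\vartheta\in(0,1)$ with
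\[
\varkappa:=\min\Big\{\frac pn-\vartheta q,\ p-2+\frac pn-\vartheta\Big\}>0,\qquad\text{and put}\quad m:=q+\frac{2q^2}\varkappa .
\]
Let $\zeta=\min\{1,(\bar\varrho-|x-x_0|)_+/(\bar\varrho-\varrho)\}$. It is non-increasing in time, and $|\nabla_y\zeta|\le1/\sigma$. Put
\[
V=1+v/k,\qquad\tilde g(s)=\tilde\varphi(y,\tau,s)/s,\qquad g_0(s)=\tilde\varphi(0,\tau,s)/s .
\]
Then $V^{p-1}\le g_0(V)\le V^{q-1}$, and $\tilde g(V)$ is comparable to $g_0(V)$ by \eqref{freeze}. At a fixed time define
\begin{align*}
e&=\int\tilde\varphi(|\nabla V|)V^{-1-\vartheta}\zeta^mdy,& F&=\int\tilde g(|\nabla V|)\zeta^{m-1}dy,\\
Y&=\int g_0(V)V^{\vartheta(q-1)}\zeta^{m-q}dy,& Z&=\int g_0(V)V^{\frac pn-\vartheta}\zeta^mdy .
\end{align*}
Let $\lambda\ge1$. Distinguishing whether or not $|\nabla V|\ge\lambda V^{1+\vartheta}/\zeta$, we get
\begin{equation}\label{split}
\tilde g(|\nabla V|)\zeta^{m-1}\le\lambda^{-1}\tilde\varphi(|\nabla V|)V^{-1-\vartheta}\zeta^m+\gamma\lambda^{q-1}g_0(V)V^{\vartheta(q-1)}\zeta^{m-q}.
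\end{equation}
Next let $f=(g_0(V)V^{-\vartheta}\zeta^m)^{1/p}$. By \eqref{pq} we have $0\le sg_0'(s)\le qg_0(s)$ and
\[
\tilde\varphi(V)(|\nabla V|/V)^p\le\tilde\varphi(|\nabla V|)+\tilde\varphi(V).
\]
The integral of $V$ over the support of $\zeta$ is at most $2|B_1|$. So the H\"older and Sobolev inequalities (recall that $p<2\le n$) give
\[
Z=\int f^pV^{p/n}dy\le\gamma\int|\nabla f|^pdy\le\gamma(e+\sigma^{-p}Y).
\]
Where $V^\varkappa\zeta^q\ge1/\delta$, the integrand of $Y$ is at most $\delta$ times that of $Z$. Elsewhere it is at most $V^{2q}\zeta^{m-q}\le\delta^{-2q/\varkappa}$. Hence $Y\le\gamma\delta e+\gamma\delta^{-2q/\varkappa}$ for $\delta\le\sigma^p/\gamma$. Together with \eqref{split} this yields, for some $m_1$ and every $\epsilon>0$,
\begin{equation}\label{slice}
\sigma^{-1}F\le\epsilon e+\gamma(\epsilon)\sigma^{-m_1},\qquad Z\le\gamma(e+\sigma^{-m_1}).
\end{equation}

(i) Use \eqref{ren} with the test function $\zeta^m$ and $-\Phi=\int_0^{v/k}\big(2-(1+s)^{-\vartheta}\big)ds$. This function lies between $v/k$ and $2v/k$, and $c=-2$. The term with $\zeta_\tau$ has the favourable sign. By \eqref{slice}, the flux term is absorbed by one half of the energy term $K_1\vartheta\int e\,d\tau$, up to $\gamma\int\sigma^{-m_1}d\tau$. This proves (i).

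(ii) The other half of the energy term gives $\int(e+Z)\,d\tau\le\gamma(1+\Gamma)$. Consider the set where $|y|<1/2$ and $v>Mk/2$. There both $V$ and the integrand of $Y$ are at most $\gamma M^{-\varkappa}$ times the integrand of $Z$. By \eqref{split} with $\lambda=M^{\varkappa/q}$, the integral of $V+\tilde g(|\nabla V|)$ over this set is at most $\gamma(1+\Gamma)M^{-\varkappa/q}$. Now use \eqref{ren} with
\[
-\Phi=\int_0^{v/k}\min\{1,(2s/M-1)_+\}\,ds
\]
and the test function $\zeta_1(y)\tau/\Gamma$, where $\zeta_1$ is a cut-off function between the radii $1/4$ and $1/2$.

(iii) Use \eqref{ren} with $\zeta^m$ and $\Phi=\int_0^{u/k}\big(1+(1+s)^{-\vartheta}\big)ds$. By \eqref{slice} we obtain \eqref{pers} and $\int(e+F+Z)\,d\tau\le\gamma(1+\Gamma)$. In the original variables this bounds the terms with $g$ in \eqref{ener}, even over $B_{r/2}$. The other two terms are then bounded by \eqref{ren} with $\Phi=2u-u^2/2$ and the test function $\zeta_1$.
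\end{proof}

\subsection{De Giorgi type lemma}

\begin{lemma}\label{dg}
Let $w\ge0$ be a super-solution in $Q=\{|y|<1\}\times(0,1)$ of an equation written in the variables \eqref{var}, where $k$ may depend on time, and let $\gamma^{-1}\le\tilde\varphi(y,\tau,1)\le\gamma$. There is $\nu_0\in(0,\frac12)$, depending only on the data, such that $|\{w<\frac12\}|\le\nu_0|Q|$ implies $w\ge\frac14$ a.e.\ in $\{|y|<\frac12\}\times(\frac12,1)$.
\end{lemma}

\begin{proof}
We have $s^p\le1+\gamma\tilde\varphi(s)$. Let $l\in[\frac14,\frac12]$, and let $\zeta$ be a cut-off function vanishing near the parabolic boundary. Then \eqref{ren} and \eqref{young} give
\[
\esssup_\tau\int(l-w)_+^2\zeta^q+\iint|\nabla(l-w)_+|^p\zeta^q\le\gamma\big(1+\|\nabla\zeta\|_\infty^q+\|\zeta_\tau\|_\infty\big)\,|\{w<l,\ \zeta>0\}| .
\]
With the usual shrinking cylinders and levels, the parabolic Sobolev inequality gives $Y_{j+1}\le\gamma^{j+1}Y_j^{1+p/n}$ for the measures $Y_j$ of the sub-level sets, as in \cite[Chapter 3]{DGV}. So $Y_j\to0$ if $Y_0$ is small.
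\end{proof}

\subsection{Capacity estimates}

Take $v=\zeta(x)\theta(t)$ with cut-off functions $\zeta,\theta$, and $G=0$, $G_0=\zeta|\theta'|$. By \eqref{freeze},
\begin{equation}\label{capcyl}
\Cp(\overline B_r\times[t_1,t_2],B_{2r})\le\gamma|B_r|\big(1+\Gamma(1,r;t_1,t_2)\big).
\end{equation}
By \eqref{G} the capacity of $S(k,r)$ is then at most $\gamma|B_r|\max\{k^{2-p},k^{2-q}\}$. Hence
\begin{equation}\label{small}
\varepsilon\Cp(S(k,r),B_{2r})\ge k|B_r|\quad\Longrightarrow\quad\min\{k^{p-1},k^{q-1}\}\le\gamma\varepsilon .
\end{equation}

\begin{lemma}\label{mucap}
Let $0\le u\le\omega\le1$ be a super-solution in $B\times\R$. For every compact $E\subset B\times\R$,
\[
\mu(E)\le\gamma\,\omega^{\min\{p,q'\}-1}\Cp(E,B).
\]
\end{lemma}

\begin{proof}
Let $(v,G,G_0)$ be an admissible triple with finite integral, and let $m=\max\{q,p'\}$. Apply Lemma~\ref{chain} to $\Phi=\big(2u-\frac{u^2}{2\omega}\big)v^m$. We may take $c_1=c_2=0$ in $B\times\R$, and $c_1=1$, $c_2=0$ in a neighbourhood of $E$. All terms have compact support, so integration gives
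\begin{multline*}
\mu(E)+\frac{K_1}\omega\iint\varphi(|\nabla u|)v^m\\
\le\frac\gamma\omega\iint v^m\Big\{g(|\nabla u|)\frac{\omega|\nabla v|}v+|\nabla u|\frac{\omega|G|}v\Big\}+\gamma\omega\iint\big(|G||\nabla v|+G_0\big).
\end{multline*}
Absorb the terms with $\nabla u$ by Young's inequality. It remains to note that
\[
v^m\varphi(\omega|\nabla v|/v)\le\omega^p\varphi(|\nabla v|),\qquad v^m\varphi^*(\omega|G|/v)\le\omega^{q'}\varphi^*(|G|).\qedhere
\]
\end{proof}

\section{Expansion of positivity}\label{s3}

\subsection{Expansion along a moving level}

Consider the equation
\begin{equation}\label{ode}
k'(t)=-\Lambda\,\frac{\varphi(x_0,t,k(t)/r)}{k(t)} .
\end{equation}
Its right-hand side is locally Lipschitz in $k>0$. So positive solutions are unique and do not cross.

\begin{proposition}\label{exp}
For every $\beta\in(0,1)$ there are $\Lambda\ge1$ and $\eta\in(0,1)$, depending only on the data and $\beta$, with the following property. Let $u\ge0$ be a super-solution near $\overline B_{2r}\times[t_1,t_2]$. Let $k$ solve \eqref{ode} with $r\le k\le1$ on $[t_1,t_2]$, and let
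\[
|\{x\in B_r:\ u(x,t_1)\ge k(t_1)\}|\ge\beta|B_r| .
\]
Then $u\ge k(t)/4$ a.e.\ in $B_{r/2}\times\{t\in(t_1,t_2):\ k(t)\le\eta k(t_1)\}$.
\end{proposition}

\begin{proof}
Use \eqref{var} with $k=k(t)$, so that $\tau=\Lambda^{-1}\log(k(t_1)/k(t))$. For $|y|<2$ we have
\[
w_\tau-\dv\tilde\A(y,\tau,\nabla w)\ge\Lambda w,\qquad\gamma^{-1}\le\tilde\varphi(y,\tau,1)\le\gamma .
\]
Let $\zeta=\min\{1,(2-|y|)_+\}$, and let $\langle\cdot\rangle$ be the mean value with respect to $\zeta^qdy$. Put
\[
\bar w=\min\{w,1\},\qquad W=\bar w(1-\bar w),\qquad F=1-(1-\bar w)^2,\qquad X(\tau)=\langle F\rangle .
\]
By the chain rule and \eqref{young}, in distributions,
\[
X'\ge2\Lambda\langle W\rangle+K_1\langle\tilde\varphi(|\nabla\bar w|)\rangle-\gamma\ge\gamma^{-1}\langle\Lambda W+|\nabla\bar w|^p\rangle-\gamma .
\]
Since $W\le1$, Young's inequality gives $\Lambda^{1/p'}W|\nabla\bar w|\le\Lambda W+|\nabla\bar w|^p$.

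The function $f=3\bar w^2-2\bar w^3$ satisfies $|\nabla f|=6W|\nabla\bar w|$ and $|F-f|\le2W$. Also $F(1-F)\le2W$. The Poincar\'e inequality $\langle|f-\langle f\rangle|\rangle\le\gamma\langle|\nabla f|\rangle$ holds for radially non-increasing weights \cite{DK}. Therefore
\[
X(1-X)=\langle F(1-F)\rangle+\langle(F-X)^2\rangle\le2\langle W\rangle+\langle|F-X|\rangle\le\gamma\langle W+W|\nabla\bar w|\rangle .
\]
We arrive at the logistic inequality
\[
X'\ge\gamma^{-1}\Lambda^{1/p'}X(1-X)-\gamma,\qquad X(0)\ge2^{-n}\beta,
\]
where $\gamma$ does not depend on $\Lambda$. Choose $\Lambda$ so that the right-hand side is at least $1$ for $2^{-n}\beta\le X\le1-2^{-n-2}\nu_0$. Comparison with the corresponding equation gives $X\ge1-2^{-n-2}\nu_0$ for $\tau\ge1$. At these times the set $\{w<\frac12\}$ occupies at most the fraction $\nu_0$ of the unit ball. Lemma~\ref{dg} on the intervals $(\tau-1,\tau)$, $\tau\ge2$, proves the claim with $\eta=e^{-2\Lambda}$.
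\end{proof}

The following consequence is needed in Section~\ref{s6}.

\begin{corollary}\label{cont}
Every solution has a continuous representative.
\end{corollary}

\begin{proof}
Suppose that $k_1:=\min\{1,\frac12(u^*(z_0)-u_*(z_0))\}>0$ at some point $z_0$. For $\delta>0$, the functions $u-u_*(z_0)+\delta$ and $u^*(z_0)+\delta-u$ are non-negative near $z_0$. Take $\beta=\frac12$ and solve \eqref{ode} with $k(t_0)=\eta k_1/4$. Choose $t_1$ with $k_1/2<k(t_1)<k_1$; then $t_1\to t_0$ as $r\to0$. At the time $t_1$ one of the two functions is at least $k_1$ on half of $B_r$. For small $r$, Proposition~\ref{exp} gives $\delta\ge\eta k_1/16$, which is false for small $\delta$.
\end{proof}

\subsection{Weak Harnack inequality at a prescribed time}

\begin{lemma}\label{dens}
There are $L\ge16$ and $c_1,\beta\in(0,1)$, depending only on the data, with the following property. Let $0\le u\le1$ be a super-solution near $\overline B_{6L\rho}\times[t_1,t]$, and let
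\[
\fint_{B_{8\rho}}u(x,t_1)\,dx\ge k\ge L^{n+1}\rho,\qquad\tfrac18<\Gamma(k,\rho;t_1,t)<4 .
\]
Then $|\{x\in B_{L\rho}:\ u(x,t)\ge c_1k\}|\ge\beta|B_{L\rho}|$.
\end{lemma}

\begin{proof}
Choose $0\le w_0\le u(\cdot,t_1)\chi_{B_{8\rho}}$ with $\int w_0\,dx=k|B_\rho|$. Let $w$ be given by Lemma~\ref{exist} in $B_{5L\rho}$ with $c=0$. Then $w\le u$ by Lemma~\ref{comp}(i), and $\int w\,dx\le k|B_\rho|$ at all times by \eqref{pen}.

By \eqref{pq}, $\Gamma(L^{-n}k,L\rho)\le L^{2n-p(n+1)}\Gamma(k,\rho)$, and the exponent is negative. Apply \eqref{pers} with the radius $L\rho$, the level $L^{-n}k$ and initial times decreasing to $t_1$. For large $L$ it gives
\[
\int_{B_{L\rho}}w(x,t)\,dx\ge\tfrac14k|B_\rho| .
\]
Fix such an $L$. Lemma~\ref{mass}(ii), with the radius $4L\rho$, the level $k$ and $\mathfrak m=0$, gives a constant $M$ for which $\int_{B_{L\rho}}(w(x,t)-Mk)_+dx\le\frac18k|B_\rho|$. Hence
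\[
\int_{B_{L\rho}}\min\{u(x,t),Mk\}\,dx\ge\tfrac18k|B_\rho| .
\]
This holds for almost all times in question, and so for all Lebesgue times of $u$ among them. Take $c_1=L^{-n}/16$ and $\beta=c_1/M$.
\end{proof}

Put
\[
Q(h,\rho;\lambda):=B_{\lambda\rho}\times\{t:\ |\Gamma(h,\rho;t)|<\lambda\}.
\]

\begin{theorem}\label{wh}
Let ($B$) hold. There are $K>4$ and $c\in(0,1)$, depending only on the data, with the following property. Let $h\ge K\rho$, and let $0\le u\le1$ be a super-solution in $Q(h,\rho;K)$. If
\[
\fint_{B_{8\rho}}u(x,t_1)\,dx\ge Kh\qquad\text{for some }t_1\text{ with }\tfrac12\le\Gamma(h,\rho;t_1)\le3,
\]
then $u\ge ch$ a.e.\ in $Q(h,\rho;c)$.
\end{theorem}

\begin{proof}
Note that $Kh\le1$. Take $L,c_1,\beta$ from Lemma~\ref{dens} and $\Lambda,\eta$ from Proposition~\ref{exp}, and put $r=L\rho$. Call a pair $(t,k)$ \emph{good} if $u(\cdot,t)\ge k$ on at least the fraction $\beta$ of $B_r$. We shall fix a small $b>0$ and then a large $K$.

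Let $t_*$ be the first time at which one of $\Gamma(h,\rho;t_1,t)$ and $\Gamma(Kh,\rho;t_1,t)$ equals $\frac18$. Then $\Gamma(h,\rho;t_*)\ge\frac38$. For $t_*<t<t_0$, continuity in the level gives some $k\in[h,Kh]$ with $\frac18<\Gamma(k,\rho;t_1,t)<4$. By Lemma~\ref{dens},
\begin{equation}\label{good}
(t,c_1h)\text{ is good for }t_*<t<t_0 .
\end{equation}
We claim that there are a solution $k$ of \eqref{ode} and a time $t'\in(t_*,t_0)$ such that
\begin{equation}\label{traj}
(t',k(t'))\text{ is good},\qquad k(t')\le Kh,\qquad bh\le k(t_0)\le\tfrac\eta2k(t').
\end{equation}
By \eqref{pq} and \eqref{B}, every solution satisfies
\begin{equation}\label{rate}
-\frac{k'}k\ge\frac1{\gamma h^2}
\begin{cases}(h/k)^\nu\varphi_1(t,h/\rho)&\text{if }\rho\le k\le h,\\ (k/h)^\nu\varphi_2(t,h/\rho)&\text{if }k\ge h,\end{cases}
\end{equation}
with $\gamma$ independent of $b$ and $K$. Let $4b/\eta\le c_1$, and solve \eqref{ode} backwards from $\hat k(t_0)=bh$.

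Suppose that $\hat k$ reaches $4bh/\eta$ in $(t_*,t_0)$. Then \eqref{traj} holds by \eqref{good}, with $k=\hat k$ and any $t'$ such that $2bh/\eta<\hat k(t')<4bh/\eta$.

Otherwise $bh\le\hat k\le4bh/\eta$ on $(t_*,t_0)$. Integrating \eqref{rate} we get $\Gamma_1(h,\rho;t_*)\le\gamma b^\nu$, and we fix $b$ so that this is at most $\frac18$. Hence $\Gamma_2(h,\rho;t_1)\ge\frac14$. If $K^\nu\ge2A$, then by \eqref{G12} there is $t'<t_0$ with $\frac18<\Gamma(Kh,\rho;t_1,t')<\frac14$. For this time
\[
t'>t_*,\qquad\Gamma_2(h,\rho;t_1,t')\le\tfrac18,\qquad\Gamma_2(h,\rho;t')\ge\tfrac18 .
\]
The pair $(t',c_1Kh)$ is good by Lemma~\ref{dens}. Let $k$ be the solution with $k(t')=c_1Kh$. It stays above $\hat k$, so $k(t_0)\ge bh$. If we had $k(t_0)>\frac\eta2k(t')$, then \eqref{rate} would give $\log(2/\eta)\ge\gamma^{-1}K^\nu$, which is false for large $K$. This proves \eqref{traj}.

Fix $K$, requiring also $K\ge L^{n+1}$ and $K\ge2L/b$. While $bh/2\le k\le Kh$ we have $|k'/k|\le\gamma h^{-2}\varphi(x_0,t,h/\rho)$. So for small $c$, $k(t)$ differs from $k(t_0)$ by a factor less than $2$ when $|\Gamma(h,\rho;t)|\le c$. For these times Proposition~\ref{exp} gives $u\ge bh/8$ in $B_{r/2}$.
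\end{proof}

\begin{corollary}\label{alt}
Let ($B$) hold, let $K\rho\le h\le1$, and let $0\le u\le1$ be a super-solution in $Q(h,\rho;K)$. Then either $u\ge ch$ a.e.\ in $Q(h,\rho;c)$, or
\[
\mu(S(h,\rho))\le\gamma h|B_\rho|\qquad\text{and}\qquad\Cp(E,B_{2\rho})\le\gamma(\omega)h|B_\rho|
\]
for every $\omega\in(0,1]$ and every compact $E\subset S(h,\rho)$ such that $u\ge\omega$ a.e.\ near $E$.
\end{corollary}

\begin{proof}
If the first alternative fails, then $\fint_{B_{8\rho}}u\,dx\le\min\{Kh,1\}$ on $I=\{\frac12<\Gamma(h,\rho;t)<3\}$. So the left-hand side of \eqref{ener}, with $r=8\rho$ and $Q=B_{2\rho}\times I$, is at most $\gamma h|B_\rho|$. This gives the bound for $\mu$.

Let $\Phi$ be smooth and non-decreasing, with $\Phi=0$ on $[0,\omega/2]$ and $\Phi=1$ on $[\omega,\infty)$. Let $\zeta$ be a cut-off function in $Q$, equal to $1$ near $S(h,\rho)$, with $|\nabla\zeta|\le2/\rho$ and $\int\sup_x|\zeta_t|\,dt\le2$. By Lemma~\ref{chain} the triple
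\[
v=\zeta\Phi(u),\qquad G=\zeta\Phi'(u)\A,\qquad G_0=\zeta|\Phi''(u)|\,\A\nabla u+\Phi'(u)|\A||\nabla\zeta|+\Phi(u)|\zeta_t|
\]
is admissible for $E$. Where $u>\omega/2$ we have $\varphi(1/\rho)\le\gamma(\omega)g(u/r)/r$ and $\Phi(u)\le2u/\omega$. Also $\varphi^*(|G|)\le\gamma(\omega)\varphi(|\nabla u|)$. So every term in the definition of the capacity is at most $\gamma(\omega)h|B_\rho|$.
\end{proof}

\section{Potential estimates, proof of Theorem \ref{th2}}\label{s4}

\subsection{The lower estimate}

\begin{lemma}\label{sel}
Let $\rho_j=2^{-j}R$ and $h_j\ge0$, with finitely many $h_j$ non-zero. There is a set $\mathcal J$ of indices with $h_j>0$ such that $\sum_{\mathcal J}h_j\ge\gamma^{-1}\sum h_j$ and
\[
Q(h_j,\rho_j;K)\subset Q(h_i,\rho_i;c)\qquad\text{for }i<j\text{ in }\mathcal J .
\]
\end{lemma}

\begin{proof}
Let $\mathcal J_0$ be the set of $j$ with $h_j>0$ and $h_j\ge2^{-|i-j|/q}h_i$ for all $i$. Given $i$ with $h_i>0$, an index $j$ maximizing $2^{-|i-j|/q}h_j$ belongs to $\mathcal J_0$ by the triangle inequality, and $h_i\le2^{-|i-j|/q}h_j$. Hence $\sum h_i\le\gamma\sum_{\mathcal J_0}h_j$. For $i<j$ in $\mathcal J_0$, \eqref{G} gives
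\[
|\Gamma(h_j,\rho_j;t)|\ge2^{(p-1)(j-i)}|\Gamma(h_i,\rho_i;t)| .
\]
Choose $J\in\mathbb N$ with $2^{(p-1)J}\ge K/c$. Let $\mathcal J$ be the residue class modulo $J$ in $\mathcal J_0$ with the largest sum.
\end{proof}

For finitely many $j$ with $D_{\mu/C}(\rho_j)>0$, choose $h_j\ge\frac12D_{\mu/C}(\rho_j)$ such that
\[
\mu(S(h_j,\rho_j))\ge Ch_j|B_{\rho_j}| .
\]
If $C$ is large, then $h_j\le1$ by Lemma~\ref{mucap} and \eqref{small}. Discard the terms with $h_j<K\rho_j$, whose sum is at most $2KR$, and apply Lemma~\ref{sel} to the others.

If $j\in\mathcal J$ and $u\ge l\ge0$ in $Q(h_j,\rho_j;K)$, then Corollary~\ref{alt} for $u-l$ gives $u\ge l+ch_j$ in $Q(h_j,\rho_j;c)$, again for large $C$. Starting from $l=0$ we obtain $u_*(z_0)\ge c\sum_{\mathcal J}h_j$. This proves the first inequality in \eqref{pot}.

\subsection{Localization lemma}

\begin{lemma}\label{loc}
There are $\epsilon_0\in(0,1)$ and $\gamma_1\ge1$, depending only on the data, with the following property. Let $r\le H\le1$ and $1\le\Gamma(H,r;t_1)\le2$. Let $0\le u\le1$ be a super-solution near $\overline B_r\times[t_1,t_0]$, let $l\ge0$, and suppose that $v=(u-l)_+$ satisfies
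\begin{equation}\label{hyp}
\fint_{B_r}v(x,t)\,dx\le\epsilon_0k\qquad\text{whenever }k\ge H,\ t\ge t_1,\ \Gamma(k,r;t)\ge1 .
\end{equation}
Then for all $t_2\in[t_1,t_0)$
\[
\int_{B_{r/2}}v(x,t_2)\,dx\le\gamma_1\Big(H|B_r|+\mu\big(\overline B_r\times[t_1,t_2]\big)\Big).
\]
\end{lemma}

\begin{proof}
Let $b\in(0,1)$ be a small constant, to be fixed below, and put
\[
\lambda=(2A/b)^{1/\nu},\qquad\epsilon_0=\frac1{16\lambda},\qquad\kappa=\frac1{2m_1},\qquad\mathfrak m=\mu(\overline B_r\times[t_1,t_2]).
\]
Define levels, gaps and radii by
\begin{gather*}
k_i=2^i\Big(\lambda H+\frac{16\,\mathfrak m}{|B_r|}\Big),\qquad\sigma_i(t)=\Gamma_2(k_i,r;t)^\kappa+(b\,2^{-i\nu})^\kappa,\\
\varrho_i(t)=r\Big(\frac12+\sum_{j=1}^i\sigma_j(t)\Big),\qquad i\ge0 .
\end{gather*}
The radii are non-increasing and absolutely continuous in $t$. By \eqref{G12},
\begin{equation}\label{G1small}
\Gamma_1(k_i,r;t_1)\le b\,2^{-i\nu}.
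\end{equation}
We prove by downward induction on $i$ that
\begin{equation}\label{ind}
\int_{B_r\cap B_{\varrho_i(t)}}v(x,t)\,dx\le k_i|B_r|\qquad\text{for }t_1\le t\le t_2 .
\end{equation}
The case $i=0$ is the lemma. If $k_i\ge1$, then \eqref{ind} holds because $v\le1$. So assume \eqref{ind} for some $i\ge1$ with $k_i<2$, and fix $t\in[t_1,t_2]$.

If $\Gamma_2(k_i,r;t)\ge b/2$, then $\Gamma(\lambda k_i,r;t)\ge1$ by \eqref{G12}. In this case \eqref{hyp} gives
\begin{equation}\label{start}
\fint_{B_r}v(x,t)\,dx\le k_i/16,
\end{equation}
which is more than we need. By \eqref{hyp} with $k=H$, inequality \eqref{start} also holds at $t_1$.

If $\Gamma_2(k_i,r;t)<b/2$, there is therefore a time $s\in[t_1,t]$ at which \eqref{start} holds and $\Gamma_2(k_i,r;s)\le b$. Indeed, either $s=t_1$ will do, or we take $s$ with $b/2<\Gamma_2(k_i,r;s)<b$. On $[s,t]$, by \eqref{G12},
\[
\sum_{j=1}^i\sigma_j\le\sum_{j=1}^i\Big\{(Ab\,2^{-(i-j)\nu})^\kappa+(b\,2^{-j\nu})^\kappa\Big\}\le\gamma b^\kappa\le\frac12
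\]
if $b$ is small. Thus $\varrho_i\le r$ on $[s,t]$.

Apply Lemma~\ref{mass}(i) on $[s,t]$ with $k=k_i$, $\bar\varrho=\varrho_i$ and $\varrho=\varrho_{i-1}$. In the last integral there, split $\varphi=\varphi_1+\varphi_2$. For the first part use $\sigma_i^{-m_1}\le(b2^{-i\nu})^{-1/2}$ and \eqref{G1small}. For the second use $\sigma_i^{-m_1}\le\Gamma_2(k_i,r;\cdot)^{-1/2}$. The integral is then at most
\[
b^{1/2}+\int_0^bz^{-1/2}dz=3b^{1/2}.
\]
Consequently
\[
\int_{B_{\varrho_{i-1}(t)}}v(x,t)\,dx\le\Big(\frac18+\frac18+3\gamma b^{1/2}\Big)k_i|B_r|\le k_{i-1}|B_r|
\]
for small $b$. This completes the induction.
\end{proof}

\subsection{The upper estimate}

Let $\mathcal I$ be the essential supremum in \eqref{pot}, and assume that $\mathbf P_R[C\mu]<\infty$. Fix a power of two $N\ge2^{q+2}$ and put
\[
\lambda=(2AN^q)^{1/\nu},\qquad\delta=\frac{\epsilon_0}{2\gamma_1N^n},\qquad\gamma_2=2^{n+1}\gamma_1 .
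\]
Define $r_j=N^{-j}R$, $D_j=D_{C\mu}(r_j)$ and
\[
H_j=2^{-j}\frac{\mathcal I}{\epsilon_0}+4\lambda\sum_{i=0}^\infty2^{-|i-j|}(D_i+r_i).
\]
Then $\frac12\le H_{j+1}/H_j\le2$ and
\begin{equation}\label{H}
\frac{H_j}{2\lambda}>\max\{D_j,r_j\},\qquad\sum_jH_j\le\gamma\big(\mathcal I+R+\mathbf P_R[C\mu]\big).
\end{equation}
We may assume that $\gamma_2H_j\le1$ for all $j$, since otherwise the estimate follows from $u\le1$. Choose times $s_j$ with $1<\Gamma(H_j,r_j;s_j)<2$. By \eqref{G} we have $\Gamma(H_{j+1},r_{j+1})\ge4\Gamma(H_j,r_j)$, so
\begin{equation}\label{lag}
\tfrac12\le\Gamma(H_j,r_j;s_j,t)\le2\qquad\text{for }s_{j+1}\le t<t_0 .
\end{equation}
Put $l_j=M\sum_{i<j}H_i$, with $M$ to be chosen. We claim that \eqref{hyp} holds with $(r,H,t_1,l)=(r_j,H_j,s_j,l_j)$ for every $j$. For $j=0$ this follows from $\mathcal I\le\epsilon_0H_0$, since $s_0>t_0-R$ for small $R$.

Assume the claim for $j$, and write $v=(u-l_j)_+$. Let $k\ge H_{j+1}$ and $t\ge s_{j+1}$ satisfy $\Gamma(k,r_{j+1};t)\ge1$. We first show that, for large $C$,
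\begin{equation}\label{mubound}
\mu\big(\overline B_{r_j}\times[s_j,t]\big)\le\delta k|B_{r_j}| .
\end{equation}
We have $\Gamma(k,r_j;t)\ge N^{-q}$, so one of its two parts is at least $N^{-q}/2$. By \eqref{G12}, $\Gamma(k',r_j;t)\ge1$ for $k'=k/\lambda$ or for $k'=\lambda k$. Join $H_j$ to $k'$ by a finite geometric progression with ratio $2^{\pm1/q}$, whose last step may be shorter. The sum of its terms is at most $\gamma k$. By \eqref{H} each term $h$ exceeds $D_j$ and $r_j$, so
\[
C\mu(S(h,r_j))<h|B_{r_j}| .
\]
Let $s\in[s_j,t]$. Along the progression, $\Gamma(h,r_j;s)$ starts with a value at most $2$, ends with a value at least $1$, and changes at each step by a factor at most $2$. So it lies in $[1,2]$ for some term $h$. Thus the sets $S(h,r_j)$ cover $\overline B_{r_j}\times[s_j,t]$, and \eqref{mubound} follows.

By Lemma~\ref{loc} and \eqref{mubound},
\[
\int_{B_{r_j/2}}v(x,s)\,dx\le\gamma_1(H_j+\delta k)|B_{r_j}|\qquad\text{for }s_j\le s\le t .
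\]
If $\delta k\ge H_j$, the right-hand side is at most $2\gamma_1\delta k|B_{r_j}|=\epsilon_0k|B_{r_{j+1}}|$, as required.

If $\delta k<H_j$, then Lemma~\ref{mass}(ii) applies on $[s_j,t]$ with the radius $r_j/2$ and the level $\gamma_2H_j$. By \eqref{lag} and \eqref{G} its clock lies between two constants depending only on the data. Hence, for $M$ large in terms of the data,
\[
\int_{B_{r_j/8}}\big(v(x,t)-MH_j\big)_+dx\le\delta k|B_{r_j}|+\frac\delta2H_j|B_{r_j}|\le2\delta k|B_{r_j}|\le\epsilon_0k|B_{r_{j+1}}| .
\]
This proves the claim for $j+1$.

Finally use \eqref{hyp} with $k=H_j$, on the interval of times $t\ge s_j$ where $\Gamma(H_j,r_j;t)\ge1$. It shows that the essential infimum of $u$ over $B_{r_j}\times(s_j,t_0)$ is at most $l_j+H_j$. These cylinders shrink to $z_0$, so $u_*(z_0)\le M\sum H_j$. By \eqref{H}, Theorem~\ref{th2} is proved.\qed

\section{Wiener criterion, proof of Theorem \ref{th1}}\label{s5}

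\subsection{Capacitary potentials and barriers}

Let $B$ be a ball, $E\subset B\times\R$ a compact set and $\omega>0$. For large $i$ let $U_i$ be the $1/i$-neighbourhood of $E$. Let $w_{ij}$ be given by Lemma~\ref{exist} with $c=j\chi_{U_i}$ and zero initial values at a time before $\overline U_i$. Integration of \eqref{pen} shows that $w_{ij}$ vanishes at all times before $U_i$, and we extend it by zero to the past. It is a super-solution in $B\times\R$ and a sub-solution in $\R^{n+1}\setminus\overline U_i$.

By Lemma~\ref{comp}(ii), along subsequences, $w_{ij}\to u_i$ a.e.\ as $j\to\infty$, and $u_i\to u$ a.e. The masses $j\iint_{U_i}(\omega-w_{ij})$ are bounded in $j$, so $u_i=\omega$ a.e.\ in $U_i$. We call $u$ a \emph{potential of $E$ in $B$ of height $\omega$}. It has the following properties:
\begin{itemize}
\item $0\le u\le\omega$, and $u=\omega$ a.e.\ in $E$;
\item $u$ vanishes for $x\notin B$ and at all times before $E$;
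\item $u$ is a super-solution in $B\times\R$ and a sub-solution in $\R^{n+1}\setminus E$.
\end{itemize}
So its Riesz measure $\mu$ in $B\times\R$ is carried by $E$, and $u_t-\dv\A\le\mu$ in $\R^{n+1}$. In particular
\begin{equation}\label{total}
\esssup_t\int u(x,t)\,dx\le\mu(E).
\end{equation}

The next lemma does not use ($B$).

\begin{lemma}\label{bar}
Suppose that $\A$ and the reflected field both have the following property. For all $0<\omega'<\min\{1,\omega\}$ and every small cylinder $Q=B_s\times(t_0-s,t_0+s)$ there is a neighbourhood $Q'$ of $z_0$ such that, for every super-solution $u\ge0$ in $Q$,
\begin{equation}\label{prop}
u\ge\omega\ \text{ a.e.\ near }Q\setminus\Theta\quad\Longrightarrow\quad u\ge\omega-\omega'\ \text{ a.e.\ in }Q'.
\end{equation}
Then $z_0$ is regular.
\end{lemma}

\begin{proof}
Let $f\in C(\partial\Theta)$, $\omega'\in(0,1)$ and $\omega=1+\max f-\min f$. Choose $s$ so that $|f-f(z_0)|\le\omega'$ on the part of $\partial\Theta$ in $Q^*=\overline B_{2s}\times[t_0-s,t_0+s]$. Let $u$ be a potential of $\overline Q\setminus\Theta$ in $B_{2s}$ of height $\omega$. Applying \eqref{prop} to the functions $u_i$, we get $u\ge\omega-\omega'$ in $Q'$. Put
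\[
w^-=f(z_0)-\omega'-\omega+u\chi_{\{t<t_0+s\}} .
\]
This is a sub-solution in $\Theta$, because its jump at $t_0+s$ is downward. It is at most $f(z_0)-\omega'$ everywhere and at most $\min f$ outside $Q^*$. So it belongs to the lower class, and $w^-\ge f(z_0)-2\omega'$ a.e.\ near $z_0$.

Let $v$ belong to the upper class and $\epsilon>0$. Then $(w^--v-\epsilon)_+$ has compact support in $\Theta$, so $w^-\le v$ a.e.\ by Lemma~\ref{comp}(i). Hence both $\underline Hf$ and $\overline Hf$ are at least $f(z_0)-2\omega'$ near $z_0$. The same argument for $-f$ and the reflected field shows that both are at most $f(z_0)+2\omega'$ near $z_0$.
\end{proof}

\subsection{Sufficiency}

Assume \eqref{W}. This condition does not involve the field, so it is enough to verify \eqref{prop} for $\A$. Given $\omega,\omega'$ and $Q$, choose $\varepsilon$ so small that $\varepsilon\gamma(\omega')<1$, with $\gamma(\omega')$ from Corollary~\ref{alt}, and that $\delta_\varepsilon\le1$, which is possible by \eqref{small}. For $\rho_j=2^{-j}$ with $\delta_\varepsilon(\rho_j)>0$ choose $h_j\ge\frac12\delta_\varepsilon(\rho_j)$ such that
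\begin{equation}\label{thick}
\varepsilon\Cp\big(S(h_j,\rho_j)\setminus\Theta,B_{2\rho_j}\big)\ge h_j|B_{\rho_j}| .
\end{equation}
Discard the terms with $h_j<K\rho_j$, and finitely many more, so that $Q(h_j,\rho_j;K)\subset Q$ for the remaining ones. The series $\sum h_j$ still diverges. Lemma~\ref{sel} gives a finite nested family $\mathcal J$ with $c\sum_{\mathcal J}h_j>\omega$.

Let $u$ be as in \eqref{prop}. Suppose that $j\in\mathcal J$ and $u\ge l$ in $Q(h_j,\rho_j;K)$, where $l\le\omega-\omega'$. The super-solution $\min\{u-l,\omega'\}$ equals $\omega'$ near $S(h_j,\rho_j)\setminus\Theta$. So \eqref{thick} excludes the second alternative of Corollary~\ref{alt}, and $u\ge l+ch_j$ in $Q(h_j,\rho_j;c)$. Starting from $l=0$, the lower bound exceeds $\omega-\omega'$ at the latest at the last index $j\in\mathcal J$. Thus \eqref{prop} holds with $Q'=Q(h_j,\rho_j;c)$ for this index, and $z_0$ is regular.

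\subsection{Necessity}

Assume that the series in \eqref{W} converges for some $\varepsilon$. With $C$ from Theorem~\ref{th2} and $\gamma$ from Lemma~\ref{mucap}, choose $\omega\in(0,1]$ such that $C\gamma\omega^{\min\{p,q'\}-1}\le\varepsilon$. Then choose $R=2^{-j_0}$ so small that Theorem~\ref{th2} applies and
\[
C\Big(R+\sum_{j\ge j_0}\delta_\varepsilon(2^{-j})\Big)\le\frac\omega4 .
\]
Take a ball $B\supset B_1$ with $\overline\Theta\subset B\times\R$. For small $s$ put $Q=B_s\times(t_0-s^q,t_0+s^q)$ and $E=\overline Q\setminus\Theta$. Let $u$ be a potential of $E$ in $B$ of height $\omega$.

The measure $\mu$ is carried by the complement of $\Theta$. So Lemma~\ref{mucap} gives
\[
C\mu(S(k,r))\le\varepsilon\Cp(S(k,r)\setminus\Theta,B_{2r}),\qquad\text{and hence}\quad D_{C\mu}(r)\le\delta_\varepsilon(r)\quad\text{for }r\le R .
\]
By \eqref{total}, Lemma~\ref{mucap} and \eqref{capcyl} we have $\int u\,dx\le\gamma|B_s|$ at all times. Fix $s$ so small that $C\gamma(s/R)^n\le\omega/4$. Theorem~\ref{th2} now gives $u_*(z_0)\le\omega/2$.

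Let $0\le f\le\omega$ be continuous and supported in $Q$, with $f(z_0)=\omega$. Every $u_i$ belongs to the upper class of $f$. Therefore $\overline Hf\le(u_i)_*\le u_i$ a.e.\ in $\Theta$, and so $\overline Hf\le u$ a.e.\ in $\Theta$. Every neighbourhood of $z_0$ contains a set of positive measure on which $u<\frac34\omega$. Since $u=\omega$ a.e.\ in $Q\setminus\Theta$, almost all such points in $Q$ lie in $\Theta$. Hence
\[
\liminf_{\Theta\ni z\to z_0}\overline Hf(z)\le\tfrac34\omega<f(z_0),
\]
and $z_0$ is irregular. Theorem~\ref{th1} is proved.\qed

\begin{remark}
Here is an example in the mixed case. Let $\frac{2n}{n+1}<p<2<q$, $\kappa\ge0$, $b>0$, and
\[
\varphi=s^p+\min\{1,|t|\}^\kappa s^q,\qquad\Theta=\{|x|<(-t)^b,\ -1<t<0\}.
\]
Then the origin is regular if and only if $b\ge1/p$ or $b>(1+\kappa)/q$. Indeed, for $0<\tau<1$,
\[
\Gamma(k,r;-\tau)=k^{p-2}r^{-p}\tau+(1+\kappa)^{-1}k^{q-2}r^{-q}\tau^{1+\kappa}.
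\]
Suppose that one of the two inequalities holds. For every fixed small $k$ and all small $r$ we then have $\Gamma(k,r;-(r/2)^{1/b})\ge2$. So $S(k,r)\setminus\Theta$ contains all points of $S(k,r)$ with $|x|\ge r/2$. By Lemma~\ref{chain}, every admissible triple satisfies $\int v^2dx\le2\iint(|G||\nabla v|+G_0)$ for a.e.\ $t$. Hence the capacity is at least $|B_r|/4$, and $\delta_\varepsilon(r)$ does not tend to zero.

Suppose that both inequalities fail. The set $S(k,r)\setminus\Theta$ is empty unless $\Gamma(k,r;-r^{1/b})\ge1$. For small $\varepsilon$, by \eqref{small}, only levels with $k^{q-2}\le\frac12$ count. So $\delta_\varepsilon(r)^{2-p}\le2r^{1/b-p}$ for small $r$, and the series converges.
\end{remark}

\section{Sharpness of condition ($B$), proof of Theorem \ref{th3}}\label{s6}

The field $\A_0$ is odd and satisfies \eqref{str}, since $g$ is strictly increasing. The implications (a)$\Rightarrow$(b) and (c)$\Rightarrow$(d) are trivial, and (b)$\Rightarrow$(c) follows from Theorem~\ref{th1}. Assume that (a) fails. We construct a point that is irregular for $\A_0$ and regular for $32\A_0$. For some $i$ it is then irregular for $2^i\A_0$ and regular for $2^{i+1}\A_0$. After a dilation of time, this contradicts (d).

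\subsection{Almost maxima of the diffusivity}

Put $\psi(s)=\varphi(s)/s^2$. We claim that there are $s_j\to\infty$ and $\lambda_j\to\infty$ such that
\begin{equation}\label{max}
\psi\le2\psi(s_j)\qquad\text{on }[s_j/\lambda_j,\lambda_js_j].
\end{equation}
If not, there are $s_0\ge\lambda>1$ such that every $s\ge s_0$ has a successor $s'\in[s/\lambda,\lambda s]$ with $\psi(s')>2\psi(s)$. A chain of successors either ends in $[1,s_0)$ or tends to infinity. If a chain starting from $s$ passes the value $\sigma$, then by counting its steps and using \eqref{pq},
\[
\psi(\sigma)\ge\gamma(\lambda)^{-1}\max\{s/\sigma,\sigma/s\}^\nu\psi(s),\qquad\nu=\frac{\log2}{\log\lambda}.
\]
If all chains end, this gives the first inequality in \eqref{B} for large $s$. If one chain tends to infinity, then $\psi\to\infty$. In that case no chain starting from a large $s$ can end, and we get the second inequality for large $s$. By \eqref{pq} either inequality extends to all $s\ge1$, contrary to the failure of (a).

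\subsection{A model problem}

Let $w$ be given by Lemma~\ref{exist} for $\A_0$ in $B_\rho(0)$, with $t_1=0$, $w_0=\omega$ and $c=0$. Put $w^{\omega,\rho}=\omega-w$. This is a super-solution in $\R^n\times(0,\infty)$, equal to $\omega$ for $|x|\ge\rho$. Extended by zero to $t<0$, it is a solution in $B_\rho\times\R$, and it is continuous there by Corollary~\ref{cont}. The equation is invariant under $u\mapsto\lambda u(x/\lambda,t/\lambda^2)$, and we choose these functions consistently with this scaling. Then
\[
U(\omega,\rho,\tau):=w^{\omega,\rho}(0,\tau)\qquad\text{satisfies}\qquad U(\lambda\omega,\lambda\rho,\lambda^2\tau)=\lambda U(\omega,\rho,\tau).
\]

\begin{lemma}\label{block}
For every $m\ge2$ there are $c_m>0$ and arbitrarily small $\rho,\tau>0$ such that
\[
a:=U(1/m,\rho,\tau)\ge c_m,\qquad U(1,\rho/2,\tau/16)<a/m .
\]
\end{lemma}

\begin{proof}
For large $s$ apply Proposition~\ref{exp} to $w^{1,1/s}$, with $r=2/s$, $\beta=\frac12$, $k(t_1)=1$ and an arbitrary $t_1>0$. The level falls to $\eta/2$ within a time at most $\gamma/\varphi(s)$. After scaling we obtain constants $T,c_0>0$ such that
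\begin{equation}\label{Ulow}
U\big(s,1,T/\psi(s)\big)\ge c_0s\qquad\text{for all large }s.
\end{equation}
Next, for $L\in\mathbb N$ and $r=\rho/L$,
\begin{equation}\label{Uup}
\tau\psi(k/r)\le\nu_0r^2\ \text{ for all }k\in[(3/4)^L\omega,\omega]\quad\Longrightarrow\quad U(\omega,\rho,\tau)\le(3/4)^L\omega .
\end{equation}
To see this, suppose that $w^{\omega,\rho}\le k=(3/4)^l\omega$ in $B_{\rho-lr}$ up to the time $\tau$, where $l<L$. Apply Lemma~\ref{dg} to $k-w^{\omega,\rho}$ in the cylinders
\[
B_r(x)\times\big(\tau-r^2/\psi(k/r),\tau\big),\qquad|x|\le\rho-(l+1)r .
\]
No restriction on $k$ and $r$ is needed, because $\varphi$ does not depend on $x$. Positive times make up at most the fraction $\nu_0$ of each cylinder. So $w^{\omega,\rho}\le3k/4$ in $B_{r/2}(x)$ up to the time $\tau$, and \eqref{Uup} follows by induction on $l$.

For $s=s_j$ from \eqref{max} put
\[
V_i=s^{-1}U\big(m^is,\,2^{-i},\,16^{-i}T/\psi(s)\big),\qquad L_i=\big\lfloor2^i\sqrt{\nu_0/(2T)}\big\rfloor .
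\]
Choose $I=I(m)$ with $L_I\ge1$ and $m^I(3/4)^{L_I}<c_0m^{-I}$. For all large $j$, \eqref{max} and \eqref{Uup} with $L=L_I$ give $V_I<c_0m^{-I}$, while $V_0\ge c_0$ by \eqref{Ulow}. So there is $i<I$ with $V_i\ge c_0m^{-i}$ and $V_{i+1}<c_0m^{-i-1}$. Scaling by $\lambda=1/(m^{i+1}s)$ gives the two inequalities of the lemma, with $c_m=c_0m^{-2I}$, $\rho\le1/s_j$ and $\tau\le T/\varphi(s_j)$.
\end{proof}

\subsection{Construction of the domain}

We choose quadruples $(m_l,\rho_l,\tau_l,a_l)$, $l=1,2,\dots$, as in Lemma~\ref{block}. The values $m=8,16,32,\dots$ are used in turn, each until the corresponding numbers $a_l$ have a sum in $[1,2]$. Since $c_m\le a_l\le1$, this takes finitely many steps. Thus
\[
m_l\to\infty,\qquad\sum_la_l=\infty,\qquad\sum_l\frac{a_l}{m_l}\le\frac12 .
\]
Put $\theta_l=\tau_l/32$, $Q_l=B_{2\rho_l}\times(-4\theta_l,4\theta_l)$ and
\[
w_l^+(x,t)=w^{1/m_l,\rho_l}\big(x,32(t+\theta_l)\big),\qquad w_l^-(x,t)=w^{1,\rho_l/2}(x,t+2\theta_l).
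\]
Then $w_l^+(0,0)=a_l$ and $w_l^-(0,0)<a_l/m_l$. We take $\rho_1,\theta_1<\frac14$. At each further step we take $\rho_{l+1}<\rho_l/4$ and $\theta_{l+1}<\theta_l/4$ so small that, by continuity,
\begin{equation}\label{next}
w_l^+>a_l/2\quad\text{and}\quad w_l^-<a_l/m_l\qquad\text{in }Q_{l+1}.
\end{equation}
The required set is
\[
\Theta=\big(B_1\times(-1,0)\big)\setminus\bigcup_l\{|x|\ge\rho_l,\ t\ge-\theta_l\},\qquad z_0=(0,0).
\]

\emph{The origin is irregular for $\A_0$.} For $J\in\mathbb N$ let $u_J=0$ for $t<-2\theta_1$, let $u_J=2$ for $t>-2\theta_{J+1}$, and let
\[
u_J=\sum_{i<l}\frac{a_i}{m_i}+w_l^-\qquad\text{for }-2\theta_l<t<-2\theta_{l+1},\quad l\le J .
\]
By \eqref{next} all jumps of $u_J$ in time are upward, so $u_J$ is a super-solution in $\R^{n+1}$. It is at least $1$ near every point of $\partial\Theta$ with $|x|<1$ and $t>-1$. Let $0\le f\le1$ be continuous, with $f(z_0)=1$ and $f=0$ for $|x|=1$ and for $t=-1$. Every $u_J$ belongs to the upper class of $f$. Therefore $\overline Hf(0,-3\theta_{l+1})\le\frac12$ for all $l$.

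\emph{The origin is regular for $32\A_0$.} We verify \eqref{prop}. Take $l_0$ so large that $Q_l\subset Q$ and $1/m_l\le\omega'$ for $l\ge l_0$. Suppose that $l\ge l_0$ and $u\ge d$ in $Q_l$, where $d\le\omega-\omega'$. The lateral boundary of $B_{\rho_l}\times(-\theta_l,\theta_l)$ lies in $Q\setminus\Theta$, so near it $u\ge\omega\ge d+w_l^+$. By Lemma~\ref{comp}(i), $u\ge d+w_l^+$ in this cylinder. By \eqref{next}, $u\ge d+a_l/2$ in $Q_{l+1}$.

Start from $d=0$ at $l=l_0$. Since $\sum a_l=\infty$, the lower bound exceeds $\omega-\omega'$ after a number of steps that does not depend on $u$. Lemma~\ref{bar} shows that the origin is regular, and Theorem~\ref{th3} is proved.\qed

\end{document}
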